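\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{cl}[Thm]{Claim}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{assumption}[Thm]{Assumption}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mD}{\mathcal{D}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\step}[2]{\par\medskip\noindent Step #1. \emph{#2}\par\nopagebreak}

\title{Characterizing projective spaces by imposing base points}
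\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of a theorem of J.-C. Chen: a projective variety $X$ of dimension $n\geq 3$ with quotient singularities, on which every curve has anticanonical degree at least $n+1$, is isomorphic to $\PP^n$. The main step is a dimension count on the affine cone over $X$. The proof uses neither stacks nor the minimal model program, and it does not assume the smooth case. It applies to any normal projective variety whose canonical divisor is $\QQ$-Cartier.
\end{abstract}
\maketitle

\section{Introduction}

Varieties are defined over $\CC$ unless another field is specified. A curve of degree $d$ in $\PP^n$ has anticanonical degree $(n+1)d$, which is at least $n+1$. Cho, Miyaoka and Shepherd-Barron showed that no other projective manifold of dimension $n$ satisfies this lower bound, and Kebekus gave a shorter proof.

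\begin{Thm}[\cite{cmsb02}, \cite{ke01}]\label{smooth}
A projective manifold $X$ of dimension $n\geq3$ such that $C\cdot(-K_X)\geq n+1$ for every curve $C\subset X$ is isomorphic to $\PP^n$.
\end{Thm}

Chen and Tseng \cite{ct05} extended this to isolated local complete intersection quotient singularities. Chen \cite[Theorem 1.2]{ch06} then proved it for arbitrary quotient singularities. Our purpose is to give a simpler proof of Chen's theorem. A variety with quotient singularities is normal and $\QQ$-factorial \cite[Proposition 5.15]{km98}, so his theorem is contained in the following statement, as is Theorem~\ref{smooth}.

\begin{Thm}\label{main}
Let $X$ be a normal projective variety of dimension $n\geq2$ with $K_X$ $\QQ$-Cartier. If
$$C\cdot(-K_X)>n\quad\text{for every curve }C\subset X,$$
then $X\cong\PP^n$.
\end{Thm}

The closest earlier result is due to Fujino, Jovinelly, Lehmann and Riedl \cite{fjlr26}. They prove, among other things, that an $n$-dimensional projective log canonical pair with an extremal ray of length greater than $n$ has underlying variety $\PP^n$. This also contains Chen's theorem, and it already has the threshold $n$. We do not treat pairs or individual extremal rays.

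These proofs, like ours, have two parts. One first finds a large family of rational curves that cannot break, and then recognizes $\PP^n$ from that family. For the first part, \cite{ch06} classifies the degenerations of a double cover of a twisted rational curve in a Deligne--Mumford stack. The proof in \cite{fjlr26} reduces to terminal Fano varieties by means of quasi-log schemes and the minimal model program. It then degenerates the very free curves of higher genus constructed in \cite{jlr25b}, using the optimal bend and break of \cite{jlr25a}. For the second part, both papers rely on the classification in \cite{cmsb02}, or on \cite{ke01} and the study of singular rational curves in \cite{ke00}. None of these results is assumed here. Besides general algebraic geometry, we need only the two textbook facts in Section~\ref{facts}.

Here is the idea. Embed $X$ in $\PP^N$, and suppose that all rational curves on $X$ have degree at least $e$. A map of degree $d$ from a curve $C$ to $X$ is a tuple $s$ of sections of a line bundle. Its leading coefficient at a point $p\in C$ lies in the affine cone over $X$, which has dimension $n+1$. Hence, in a closed family of tuples, it takes at most $n+1$ conditions to raise the order of vanishing at $p$. The order then rises by at least $e$, because rational curves split off. Suppose that all $n+1$ conditions are needed and that the order rises by less than $2e$. Then the curves which split off cannot break, and they join one point $v$ to every other point of $X$. If all such points $v$ are singular, the next step takes at most $n-1$ conditions. The average is then at most $n$ conditions for each $e$ units of degree, so the family has dimension at most $nd/e$ plus a constant. Mori's Frobenius argument produces families larger than this. Therefore some $v$ is a smooth point, and a direct study of the curves through it shows that $X\cong\PP^n$.

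Section~\ref{sec2} recalls the two facts and explains how base points give rise to rational curves. Section~\ref{sec3} contains the dimension count (Proposition~\ref{count}). Section~\ref{sec4} completes the proof and says which parts of the last argument come from earlier work.

\section{Maps from curves and their base points}\label{sec2}

In this section $X\subset\PP^N$ is a projective variety of dimension $n$ over an algebraically closed field $k$. Degrees are taken with respect to $\mO_X(1)$. A rational curve is always reduced and irreducible.

\subsection{Two standard facts}\label{facts}
Let $C$ be a smooth projective curve of genus $g$. We write $\Mor_d(C,X)$ for the scheme of morphisms of degree $d$. It is of finite type.

\begin{Fact}[Mori; {\cite[II.1.2, II.1.7]{ko96}}]\label{def}
Let $f:C\to X$ have image in $X_{reg}$, and let $\Sigma\subset C$ be a finite set. The space of morphisms which agree with $f$ on $\Sigma$ has dimension at least $\deg f^*T_X+n(1-g-|\Sigma|)$ at $[f]$.
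\end{Fact}

\begin{Fact}[{\cite[II.2.2, II.2.8, II.2.12]{ko96}}]\label{chow}
Let $k=\CC$. A limit of rational curves in the Chow variety of $X$ is a cycle whose components are rational curves. Let $H$ be the normalization of an irreducible closed subset of the Chow variety all of whose points are rational curves, and let $U$ be the normalization of the universal cycle over $H$. Then $U\to H$ is smooth with fibers $\PP^1$, and each fiber maps birationally onto the corresponding curve.
\end{Fact}

\subsection{Tuples of sections}
For a line bundle $L$ on $C$, let
$$Q(L)\subset H^0(C,L)^{\oplus(N+1)}$$
be the closed cone of tuples that satisfy the homogeneous equations of $X$. A nonzero $s\in Q(L)$ has a base divisor $D_s=\sum_p(\ord_ps)\,p$, where $\ord_ps$ is the least order of vanishing at $p$ of an entry of $s$. Dividing by $D_s$ gives a morphism $f_s:C\to X$.

Such tuples are often called quasi-maps, after Drinfeld. The next lemma is the classical computation behind Mori's bend and break \cite{mo79}.

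\begin{Lem}\label{limit}
Let $T$ be a smooth curve, $o\in T$ and $p\in C$. Let $t\mapsto s_t$ be a morphism $T\to Q(L)\setminus\{0\}$. Let $D$ and $y$ be the limits of $D_{s_t}$ and of $f_{s_t}(p)$ as $t\to o$, $t\neq o$. Then
$$\ord_ps_o=\mult_pD+\deg Z,$$
where $Z$ is an effective cycle of rational curves on $X$. If $Z=0$ then $y=f_{s_o}(p)$. Otherwise $Z$ passes through both $y$ and $f_{s_o}(p)$.
\end{Lem}

\begin{proof}
View the family as a tuple of sections on $C\times T$. Let $\mD$ be the greatest common divisor of its entries, and let $s'$ be the tuple obtained by dividing by $\mD$. Then $\mD$ contains no fiber of $C\times T\to T$, and $s'$ has finitely many zeros. Thus $D=\mD|_{C\times\{o\}}$ and $\ord_ps_o=\mult_pD+\ord_ps'_o$.

Work in a neighborhood of $(p,o)$ on which $L$ is trivial and $s'$ vanishes at most at $(p,o)$. Blow up points over $(p,o)$ until the entries of $s'$ generate an invertible ideal $\mO(-G)$. The divisor $G$ is exceptional, and $s'$ now defines a morphism $\psi$ to $X$ with $\psi^*\mO_X(1)\cong\mO(-G)$. Write the fiber over $o$ as $C'+E$, with $C'$ the strict transform and $E$ exceptional. Since $G\cdot(C'+E)=0$,
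$$\ord_ps'_o=G\cdot C'=-G\cdot E=\deg\psi_*E.$$
Put $Z=\psi_*E$. The preimage of $(p,o)$ is connected, and it meets both $C'$ and the strict transform of $\{p\}\times T$. Its image under $\psi$ therefore contains $f_{s_o}(p)$ and $y$. This image is a point if $Z=0$, and is the support of $Z$ otherwise.
\end{proof}

\section{Short rational curves}\label{sec3}

The following setting is used in the rest of the paper.

\begin{assumption}\label{assu}
$X\subset\PP^N$ is a projective variety of dimension $n\geq2$ over an algebraically closed field $k$, and $e$ is a positive integer such that every rational curve on $X$ has degree at least $e$.
\end{assumption}

\begin{Def}
A rational curve on $X$ is \emph{short} if its degree is less than $2e$. A point $v\in X$ is a \emph{center} if the union of the short curves through $v$ is dense in $X$.
\end{Def}

A nonzero effective cycle of rational curves has degree at least $e$. If its degree is less than $2e$, it is a single short curve.

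We want to find a center which is a smooth point of $X$. A singular center is not enough.

\begin{Ex}
Let $X\subset\PP^{n+1}$ be the cone over a smooth quadric, and take $e=1$. The short curves are the lines, and the vertex is the only center. Here $-K_X=\mO_X(n)$, so the inequality in Theorem~\ref{main} must be strict.
\end{Ex}

\begin{Prop}\label{count}
Under Assumption~\ref{assu}, suppose that all centers lie in a closed subset of dimension at most $n-2$. Then, for every smooth projective curve $C$ of genus $g$ and every $d\geq0$,
$$\dim\Mor_d(C,X)\leq\frac{nd}{e}+2n+g.$$
\end{Prop}

\begin{proof}
Consider the morphism $\Mor_d(C,X)\to\Pic^d(C)$ given by $f\mapsto f^*\mO_X(1)$. Its target has dimension $g$, and its fiber over $L$ is the image of the open set of tuples in $Q(L)$ without base points. So let $M$ be an irreducible component of $Q(L)$ whose general member has no base points. It suffices to prove that $\dim M\leq nd/e+2n$.

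Join a nonzero $s\in M$ to a general member by a curve in $M$, and apply Lemma~\ref{limit} with $D=0$. This shows that
\begin{equation}\label{mult}
\text{every point of $D_s$ has multiplicity at least $e$.}
\end{equation}

\step{1}{A chain of cones.}
Fix $p\in C$, a local parameter $z$ at $p$, and a trivialization of $L$ near $p$. We define irreducible closed cones
$$M=M_0\supsetneq M_1\supsetneq\dots\supsetneq M_r\supsetneq M_{r+1}=\{0\}.$$
Given $M_i\neq\{0\}$, let $m_i$ be the least value of $\ord_p$ on $M_i\setminus\{0\}$. Let $a_i:M_i\to k^{N+1}$ send a tuple to its coefficient of $z^{m_i}$. Take for $M_{i+1}$ any irreducible component of $a_i^{-1}(0)$. Then $0=m_0<\dots<m_r\leq d$.

If $a_i(s)\neq0$, then $[a_i(s)]=f_s(p)\in X$. Let $W_i\subset X$ be the closure of the set of these points, and put $c_i=\dim M_i-\dim M_{i+1}$. Since $a_i$ maps $M_i$ into the affine cone over $W_i$, the theorem on dimensions of fibers gives
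\begin{equation}\label{cost}
c_i\leq\dim W_i+1\leq n+1.
\end{equation}

\step{2}{Comparing two consecutive cones.}

\begin{cl}\label{jump}
Let $i<r$. Then $m_{i+1}-m_i\geq e$. If $m_{i+1}-m_i<2e$ and $c_i=n+1$, then $c_{i+1}\leq n-1$.
\end{cl}

Let $\Gamma\subset M_i\times X$ be the closure of the graph of $s\mapsto[a_i(s)]$. It is irreducible and maps onto $M_i$. Take any $s\in M_{i+1}$ with $\ord_ps=m_{i+1}$, and any $y$ with $(s,y)\in\Gamma$. Choose an irreducible curve in $\Gamma$ through $(s,y)$ on which $a_i$ is not identically zero. Its normalization gives a family $s_t$ with $s_o=s$, such that $\ord_ps_t=m_i$ for general $t$ and $f_{s_t}(p)\to y$. By Lemma~\ref{limit},
$$m_{i+1}-m_i=\mult_pD'+\deg Z,$$
where $D'$ is the limit of the effective divisors $D_{s_t}-m_ip$.

By \eqref{mult}, all points of these divisors have multiplicity at least $e$. This condition is closed: in a given degree, it describes the union of the images of finitely many maps $(p_1,\dots,p_l)\mapsto\sum\mu_jp_j$ with all $\mu_j\geq e$. So it holds for $D'$ too. Thus each of $\mult_pD'$ and $\deg Z$ is either zero or at least $e$. Their sum is positive, which proves the first assertion. Moreover, if $m_{i+1}-m_i<2e$, then either $y=f_s(p)$, or $Z$ is a short curve through $y$ and $f_s(p)$.

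Suppose in addition that $c_i=n+1$. On $\Gamma$ the vector $a_i$ is a multiple of the coordinate vector of the point of $X$. Hence the locus $\{a_i=0\}\subset\Gamma$ is locally given by one equation, and has pure dimension $\dim M_i-1$. This locus maps properly onto $a_i^{-1}(0)$, so one of its components maps onto $M_{i+1}$. All fibers of that map have dimension at least $c_i-1=n$. It follows that $M_{i+1}\times X\subset\Gamma$.

The point $y$ above can therefore be any point of $X$. So $f_s(p)$ is a center for every $s\in M_{i+1}$ of order $m_{i+1}$. Hence $\dim W_{i+1}\leq n-2$, and \eqref{cost} gives $c_{i+1}\leq n-1$. The claim is proved.

\step{3}{Summing along the chain.}
Put $w_i=(m_{i+1}-m_i)/e$ for $i<r$, and $w_r=2$. By Claim~\ref{jump}, $w_i\geq1$ for all $i$. Since $n+1\leq2n$, we have $c_i\leq nw_i$ unless $c_i=n+1$ and $w_i<2$. In that exceptional case $i<r$, the index $i+1$ is not exceptional, and
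$$c_i+c_{i+1}\leq2n\leq n(w_i+w_{i+1}),$$
again by the claim. Pairing each exceptional index with its successor, we obtain
\[
\dim M=\sum_{i=0}^rc_i\leq n\sum_{i=0}^rw_i=\frac{nm_r}{e}+2n\leq\frac{nd}{e}+2n.\qedhere
\]
\end{proof}

We now compare this upper bound with Mori's lower bound.

\begin{Prop}\label{center}
Let $X$ be as in Theorem~\ref{main}. There are an embedding $X\subset\PP^N$ and an integer $e$ satisfying Assumption~\ref{assu} for which some smooth point of $X$ is a center.
\end{Prop}

\begin{proof}
A multiple of $K_X$ is Cartier, so there is a rational number $\lambda>n$ such that every curve has anticanonical degree at least $\lambda$. In particular $-K_X$ is nef. Since $X$ is normal, a general complete intersection curve $C$ is smooth and lies in $X_{reg}$. Let $g$ be its genus, and put $\kappa=C\cdot(-K_X)=\deg T_X|_C>0$.

Let $A$ be an ample divisor and $\epsilon>0$ a rational number. Then $-K_X+\epsilon A$ is ample. Embed $X$ by $m(-K_X+\epsilon A)$ with $m$ sufficiently divisible, and put $e=m\lambda$. Every curve has degree at least $e$. For $\epsilon$ small enough,
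\begin{equation}\label{slope}
\frac{n\deg C}{e}=\frac n\lambda\,(\kappa+\epsilon\,C\cdot A)<\kappa.
\end{equation}

Suppose that all centers lie in $X_{sing}$, which has dimension at most $n-2$. Choose models $C_R\subset X_R\subset\PP^N_R$ over a finitely generated subring $R\subset\CC$. After shrinking $\Spec R$, every geometric fiber is a variety of dimension $n$ with a smooth curve in its smooth locus, and $g$, $\deg C$ and $\kappa$ are the same in all fibers.

The hypotheses of Proposition~\ref{count} also hold in every geometric fiber, after further shrinking. Indeed, the relative schemes $\Mor_j(\PP^1,X_R)$ are of finite type over $R$. For $0<j<e$ their generic fibers are empty, so we may assume that they are empty. Next, let $J$ be the image of the evaluation map
$$\coprod_{0<j<2e}\Mor_j(\PP^1,X_R)\times\PP^1\times\PP^1\longrightarrow X_R\times_RX_R.$$
It is constructible. In each geometric fiber, the centers are the points over which the first projection $J\to X_R$ has a fiber of dimension $n$. These points form a constructible subset of $X_R$. Its generic fiber over $\Spec R$ has dimension at most $n-2$, so we may assume the same of all its fibers.

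Now take the fiber $C'\subset X'$ over a closed point of $\Spec R$, and extend scalars to the algebraic closure of the finite residue field. The powers of Frobenius are endomorphisms of $C'$ of arbitrarily large degree $q$. Compose them with the inclusion of $C'$ in $X'$. Fact~\ref{def} and Proposition~\ref{count} give
$$q\kappa+n(1-g)\leq\dim\Mor_{q\deg C}(C',X')\leq q\,\frac{n\deg C}{e}+2n+g.$$
For large $q$ this contradicts \eqref{slope}.
\end{proof}

\section{The curves through a smooth center, and some remarks}\label{sec4}

We are again over $\CC$. Theorem~\ref{main} follows from Proposition~\ref{center} and the next proposition.

\begin{Prop}\label{recognize}
Under Assumption~\ref{assu}, suppose that $k=\CC$, that $X$ is normal, and that some smooth point $x\in X$ is a center. Then $X\cong\PP^n$.
\end{Prop}

\begin{proof}
By Fact~\ref{chow}, a limit of short curves is a short curve. So the short curves through $x$ form a projective subset of the Chow variety. Each of its finitely many components gives a $\PP^1$-bundle $\pi:U\to H$ of normal projective varieties and an evaluation morphism $\iota:U\to X$.

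We shall twice pull $U$ back to a smooth projective curve $B$ with a nonconstant map to $H$. On the ruled surface $S=U\times_HB$, let $h$ be the pull-back of $\mO_X(1)$ and $\Phi$ the class of a fiber. Two sections $\sigma_1,\sigma_2$ differ numerically by a multiple of $\Phi$. Intersecting with $h$ determines the multiple:
\begin{equation}\label{sections}
\sigma_2\equiv\sigma_1+\frac{h\cdot\sigma_2-h\cdot\sigma_1}{h\cdot\Phi}\,\Phi.
\end{equation}

\step{1}{The fibers of $\iota$.}
For each $y\in X$, including $y=x$, there are only finitely many pairs $u\neq u'$ in a common fiber of $\pi$ with $\iota(u)=x$ and $\iota(u')=y$. Otherwise a curve of such pairs gives a surface $S$ with distinct sections $\sigma_1,\sigma_2$ such that $h\cdot\sigma_1=h\cdot\sigma_2=0$. The image of $S$ in $X$ is a surface, so $h^2>0$, and the Hodge index theorem gives $\sigma_1^2<0$. But \eqref{sections} gives $\sigma_1^2=\sigma_1\cdot\sigma_2\geq0$.

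Thus $\iota$ is finite over $X\setminus\{x\}$, and $\dim H\leq n-1$ for every component. Since $x$ is a center, we can fix a component for which $\iota$ is surjective. It has $\dim H=n-1$. The case $y=x$ shows that the finite surjection $\iota^{-1}(x)\to H$ is bijective outside a finite subset of $H$. As $H$ is normal, $\iota^{-1}(x)$ is the union of a section $\sigma$ and a finite set.

Let
$$U\xrightarrow{\ \alpha\ }Y\xrightarrow{\ \beta\ }X$$
be the Stein factorization of $\iota$. Then $Y$ is normal and $\beta$ is finite. The map $\alpha$ contracts $\sigma$ to a point $o$ and is an isomorphism elsewhere.

\step{2}{The general curve.}
Choose a proper closed subset $\Delta\subset X$ containing $X_{sing}$ such that $\iota$ is \'etale over $X\setminus\Delta$. Let $F$ be a general fiber of $\pi$. Put $f=\iota|_F$, $\ell=f(F)$ and $u=F\cap\sigma$. Then $U$ is smooth along $F$, and $\ell\not\subset\Delta$. No other fiber maps onto $\ell$, because $H$ is birational to its image in the Chow variety. Also $\ell\subset X_{reg}$, because $\dim\iota^{-1}(X_{sing})\leq n-2<\dim H$.

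A nonconstant map $\PP^1\to X$ of degree less than $2e$ is the normalization of a short curve. By Step 1, the deformations of $f$ which send $u$ to $x$ therefore have dimension at most $(n-1)+2$. Fact~\ref{def} gives $\deg f^*T_X\leq n+1$. Since $\deg T_U|_F=2$, the Jacobian determinant of $\iota$ restricts on $F$ to a nonzero section of a line bundle of degree at most $n-1$.

Take analytic coordinates centered at $x$, and coordinates $(z,t_1,\dots,t_{n-1})$ at $u$ with $\sigma=\{z=0\}$ and $F=\{t=0\}$. Then $\iota=z\,\phi(z,t)$ for a vector-valued function $\phi$, and the Jacobian determinant is
$$z^{n-1}\det\bigl(\phi+z\,\partial_z\phi,\ \partial_{t_1}\phi,\dots,\partial_{t_{n-1}}\phi\bigr).$$
The factor $z^{n-1}$ accounts for all of its zeros on $F$. In particular the vectors $\phi,\partial_{t_1}\phi,\dots,\partial_{t_{n-1}}\phi$ are independent at $u$. We conclude:
\begin{enumerate}
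\item[(a)] $\iota$ is \'etale along $F\setminus\{u\}$.
\item[(b)] Near $u$, the map $\iota$ lifts to a local isomorphism to the blow-up of $X$ at $x$, taking $\sigma$ to the exceptional divisor.
\item[(c)] $f$ is an immersion, and its normal bundle $N_f=f^*T_X/T_F$ is $\mO_{\PP^1}(1)^{\oplus(n-1)}$.
\end{enumerate}
For (c), note that $N_{F/U}$ is trivial. The map $N_{F/U}\to N_f$ is an isomorphism away from $u$, and near $u$ it is $z$ times an isomorphism.

\step{3}{The map $\beta$ is \'etale at $o$.}
A finite map of degree one onto a smooth analytic germ is an isomorphism. So it is enough to show that $(Y,o)\to(X,x)$ has degree one.

Suppose that the degree is at least two. Take smooth points of $\ell$ outside $\Delta$ which tend to $x$. Each has at least two preimages near $o$, but only one on $\alpha(F)$. This gives a sequence in the one-dimensional set $\iota^{-1}(\ell\setminus\{x\})$ which avoids $F$ and accumulates on $\sigma$. Hence there is an irreducible curve $B_0\neq F$ in $U$ which maps onto $\ell$ and meets $\sigma$. By the choice of $F$, it is not a fiber of $\pi$.

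Let $B$ be the normalization of $B_0$. The map $B\to\ell$ lifts to a map $\nu:B\to F$, of degree $b$ say. The surface $S=U\times_HB$ has the section $\sigma_1$ coming from $\sigma$ and the tautological section $\sigma_2$ coming from $B_0$. They are distinct and they meet. We have $h\cdot\sigma_1=0$ and $h\cdot\sigma_2=b\deg\ell=b\,(h\cdot\Phi)$. So \eqref{sections} gives
$$\sigma_2^2=\sigma_1\cdot\sigma_2+b>b.$$
On the other hand, $S\to X$ is an immersion at a general point of $\sigma_2$, since $B\to H$ is generically unramified and $\ell\not\subset\Delta$. Its differential therefore induces a nonzero map $N_{\sigma_2/S}\to\nu^*N_f$. By (c), the target is a sum of line bundles of degree $b$. Thus $\sigma_2^2\leq b$, a contradiction.

\step{4}{The variety $Y$ is $\PP^n$, and $\alpha(F)$ is a line.}
By Step 3, $Y$ is smooth at $o$. By (b), a function of multiplicity $j$ at $o$ pulls back to a function of order exactly $j$ along $\sigma$. Hence $\alpha_*\mO_U(-j\sigma)=\mathfrak m_o^j$ for all $j\geq0$, where $\mathfrak m_o$ is the ideal sheaf of $o$.

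The divisor $\sigma$ is Cartier, being a section of $\pi$. Let $A$ be a hyperplane section of $U$ not containing $\sigma$. Then $\alpha_*A$ is a Cartier divisor through $o$, so $\alpha^*\alpha_*A=A+c\sigma$ with $c>0$. Thus $-\sigma$ is $\alpha$-ample, and
$$U\cong\Proj_Y\bigoplus_{j\geq0}\alpha_*\mO_U(-j\sigma)$$
is the blow-up of $Y$ at $o$. In particular $H\cong\sigma\cong\PP^{n-1}$ and $\mO_\sigma(\sigma)\cong\mO_{\PP^{n-1}}(-1)$.

The resulting exact sequence
$$0\to\mO_{\PP^{n-1}}\to\pi_*\mO_U(\sigma)\to\mO_{\PP^{n-1}}(-1)\to0$$
splits, because $H^1(\PP^{n-1},\mO(1))=0$. So $U\cong\PP(\mO\oplus\mO(-1))$ is also the blow-up of $\PP^n$ at a point, with exceptional divisor $\sigma$. Contracting $\sigma$ gives $Y\cong\PP^n$, and the fibers of $\pi$ become the lines through $o$.

\step{5}{The map $\beta:\PP^n\to X$ is an isomorphism.}
Let $P=\beta^{-1}(X_{reg})$. Its complement in $\PP^n$ has codimension at least two, so $P$ is simply connected. The ramification locus of $P\to X_{reg}$ is a divisor. By (a) and Step 3, its closure misses the line $\alpha(F)$, so it is empty. Hence $P\to X_{reg}$ is the universal covering, and in particular it is Galois. Its deck transformations extend to $\PP^n$, which is the normalization of $X$ in the function field of $P$.

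Suppose that $\gamma\neq1$ is a deck transformation. It has finite order, so it is represented by a diagonalizable matrix that is not scalar. Two eigenvectors with different eigenvalues span a line $\Lambda$ on which $\gamma$ acts nontrivially. Since $\beta\circ\gamma=\beta$, the map $\Lambda\to\beta(\Lambda)$ has degree at least two. The bundle $\beta^*\mO_X(1)$ has the same degree on $\Lambda$ as on $\alpha(F)$. So the rational curve $\beta(\Lambda)$ has degree at most $\frac12\deg\ell<e$, contrary to Assumption~\ref{assu}.

Thus $\beta$ is finite and birational. As $X$ is normal, $\beta$ is an isomorphism.
\end{proof}

\begin{Rem}
Proposition~\ref{recognize} is a variant of the main theorem of \cite{cmsb02}, and its proof has the outline used there and in \cite{ke01}. Step 1 is Mori's bend and break. The intersection numbers in Step 3 were computed by Miyaoka (see \cite[V.3.7.5]{ko96}), and the bound on $\sigma_2^2$ comes from \cite{cmsb02}; we follow the account in \cite[Section 3.1]{ke01}. The splitting at the end of Step 4 goes back to \cite{mo79}, and the description of $X$ as a quotient of $\PP^n$ in Step 5 to \cite{cmsb02}. Our change is to use the Jacobian computation in Step 2 and the first half of Step 4 in place of the results of \cite{ke00}. This is why $x$ need only be smooth, and not general.
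\end{Rem}

\begin{Rem}
With no hypothesis on centers, \eqref{cost} and the first assertion of Claim~\ref{jump} still give
$$\dim\Mor_d(C,X)\leq(n+1)(d/e+1)+g.$$
That rational curves can be split off at a cost of $n+1$ parameters each was discovered by Jovinelly, Lehmann and Riedl \cite{jlr25a}. The plan of degenerating curves of high degree to reach the unbreakable family is that of \cite{fjlr26}. In the present proof, $n+1$ appears as the dimension of the affine cone, and the family comes from the case of equality in \eqref{cost}.
\end{Rem}

\begin{thebibliography}{CMSB02}

\bibitem[Ch06]{ch06} J.-C. Chen, \emph{Characterizing projective spaces for varieties with at most quotient singularities}, arXiv:math/0604522, 2006.

\bibitem[CT05]{ct05} J.-C. Chen and H.-H. Tseng, \emph{Note on characterizations of projective spaces}, arXiv:math/0509649, 2005.

\bibitem[CMSB02]{cmsb02} K. Cho, Y. Miyaoka and N. I. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Higher dimensional birational geometry (Kyoto, 1997), Adv. Stud. Pure Math. 35, Math. Soc. Japan, 2002, 1--88.

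\bibitem[FJLR26]{fjlr26} O. Fujino, E. Jovinelly, B. Lehmann and E. Riedl, \emph{A characterization of projective space via lengths of extremal rays}, arXiv:2602.22192, 2026.

\bibitem[JLR25a]{jlr25a} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Optimal bounds in Bend-and-Break}, preprint, 2025.

\bibitem[JLR25b]{jlr25b} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Free curves and fundamental groups}, preprint, 2025.

\bibitem[Ke00]{ke00} S. Kebekus, \emph{Families of singular rational curves}, J. Algebraic Geom. 11 (2002), 245--256.

\bibitem[Ke01]{ke01} S. Kebekus, \emph{Characterizing the projective space after Cho, Miyaoka and Shepherd-Barron}, Complex geometry (G\"ottingen, 2000), Springer, 2002, 147--155; arXiv:math/0107069.

\bibitem[Ko96]{ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KM98]{km98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

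\bibitem[Mo79]{mo79} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979), 593--606.

\end{thebibliography}
\end{document}
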